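\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand*{\bits}{\{0,1\}}
\newcommand*{\cY}{\mathcal{Y}}
\newcommand*{\cU}{\mathcal{U}}
\newcommand*{\ba}{\mathbf{a}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\Hmax}{H_{\mathrm{max}}}
\newcommand*{\Adv}{\mathrm{Adv}}
\newcommand*{\tg}{\tilde g}
\DeclareMathOperator{\E}{E}

\title{On the Depth of Black-Box Pseudorandom Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  How often must a pseudorandom function call the length-doubling
  generator from which it is built? And how far can a seed be stretched
  if the generator's answers are never fed back into it? We answer both
  questions for fully black-box constructions. A pseudorandom function
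  needs $\omega(\log n)$ sequential calls, so the construction of
  Goldreich, Goldwasser, and Micali, with Levin's domain extension, is
  optimal. Until now, not even a single call had been excluded. More
  generally, a round of parallel calls to a generator from $n$ to $b$
  bits can multiply the number of pseudorandom bits by at most
  $b/(n-O(\log n))$. Both results come from a bound on the smooth
  max-entropy of the output when a small random part of the generator's
  table is erased.
\end{abstract}

\section{Introduction}

\subsection{Black-box constructions}

Goldreich, Goldwasser, and Micali~\cite{GGM86} showed how to turn a
pseudorandom generator into a pseudorandom function. Their construction
calls the generator once per input bit, and each call depends on the
preceding answer. Levin~\cite{Lev87} shortened this chain by first
hashing the input. Whether any construction can do better has remained
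open; see~\cite{MV11,BMM24,ADV26}.

To state the question precisely, fix a polynomially bounded function
$b$. An \emph{oracle} $g$ maps $\bits^\ell$ to $\bits^{b(\ell)}$ for each
$\ell$. We treat two cases together.
\begin{itemize}
\item In the \emph{generator case}, $b(\ell)>\ell$. The \emph{advantage}
  of a circuit $A$ against $g$ at length $\ell$ is
  $|\Pr[A(g(x))=1]-\Pr[A(v)=1]|$, for uniform $x\in\bits^\ell$ and
  $v\in\bits^{b(\ell)}$.
\item In the \emph{permutation case}, $b(\ell)=\ell$ and $g$ is a
  permutation. The advantage is $\Pr[A(g(x))=x]$.
\end{itemize}
The \emph{size} of a circuit is the length of its description, which we
take to be at least the number of its gates and wires. Logarithms are
to base two.

\begin{definition}
  A \emph{construction} is a deterministic polynomial-time oracle
  algorithm with security parameter $n$. A \emph{generator construction}
  computes $G^g:\bits^{s}\to\bits^{m}$, and a \emph{function
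  construction} computes $F^g:\bits^{s}\times\bits^{d}\to\bits$. It has
  $c$ \emph{rounds} if its calls come in at most $c$ batches, each
  determined by the input and the answers to earlier batches. Here
  $s,m,d,c$ are functions of $n$, and the bounds on time and rounds hold
  for all answers of the right length.
\end{definition}

A distinguisher for $G$ must tell $G^g(z)$, for uniform $z$, from a
uniform string. A distinguisher for $F$ receives independent uniform
inputs $a_1,a_2,\ldots$ with labels, and must tell the labels
$F^g(z,a_i)$ from those of a random function. Thus $F$ only has to be a
\emph{weak} pseudorandom function with one output bit.

\begin{definition}\label{def:bb}
  A construction is \emph{black-box secure} if the following holds for
  every $g$ and every further oracle $D$. If it has polynomial-size
  distinguishers with $g$- and $D$-gates whose advantage is at least
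  $1/4$ for infinitely many $n$, then some polynomial-size circuits with
  $g$- and $D$-gates have non-negligible advantage against $g$.
\end{definition}

Every fully black-box construction~\cite{RTV04} has this property, as
one sees by composing its reduction with the distinguisher. The
reduction may be adaptive and non-uniform, and its running time may
depend on the number of queries the distinguisher makes. The known upper
bound is the following.

\begin{proposition}[\cite{GGM86,Lev87}]\label{prop:ggm}
  Let $b(\ell)=2\ell$, and let $c(n)\le n$ be efficiently computable
  with $c(n)=\omega(\log n)$. There is a fully black-box pseudorandom
  function on $n$-bit inputs which makes $c(n)$ calls to $g$.
\end{proposition}

\subsection{Contributions of this paper}

Our first result is that Proposition~\ref{prop:ggm} cannot be improved.

\begin{theorem}\label{thm:prf}
  Let $b(\ell)=2\ell$. Every black-box secure function construction with
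  input length $d=\omega(\log n)$ has $\omega(\log n)$ rounds. In
  particular, it makes $\omega(\log n)$ calls.
\end{theorem}

The key length and the number of calls per round may be arbitrary
polynomials, and the calls may have any lengths. The condition on $d$ is
needed, since for $d=O(\log n)$ the key can hold the whole truth table.

For constructions which call $g$ at one length, we determine what a
round is worth for every stretch.

\begin{theorem}\label{thm:tradeoff}
  In either case, consider a black-box secure construction with $c$
  rounds which calls $g$ only on $n$-bit inputs. Write
  \[
    \beta_C:=\frac{b(n)}{n-C\log n}\ .
  \]
  \begin{itemize}
  \item[(a)] For a generator construction, there is a constant $C$ such
    that $m<(s+4)\,\beta_C^{\,c}$ for all large $n$.
  \item[(b)] For a function construction with $d=\omega(\log n)$ and any
    constant $k$, there is a constant $C$ such that
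    $\beta_C^{\,c}\ge n^k$ for all large $n$.
  \end{itemize}
\end{theorem}

Suppose, for instance, that $g$ is a one-way permutation or a generator
with one bit of stretch. Then a non-adaptive construction gains only
$O(1+s\log(n)/n)$ bits, however it processes the answers. Doubling the
seed takes $\Omega(n/\log n)$ rounds, and a pseudorandom function takes
$\Omega(n)$ rounds. If instead $b(n)-n=\omega(\log n)$, part~(b) gives
$c=\omega(\log n/\log(b(n)/n))$.

Behind both theorems is an entropy estimate. For an oracle algorithm $G$
and a set $X$ of oracle inputs, let
\[
  \cY_G(g,X):=\bigl\{G^h(z)\;:\;z\in\bits^s,\
     h(x)=g(x)\text{ for all }x\notin X\bigr\}.
\]
These are the outputs which remain possible once the entries of $g$ in
$X$ are erased. Here $h$ ranges over all oracles with the given lengths,
even in the permutation case.

\begin{theorem}\label{thm:moment}
  Let $G$ have seed length $s$ and make at most $q$ calls in $c$ rounds,
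  where $q,c\ge1$. Fix $g$, and let $X$ contain each string $x$
  independently with probability $p_x$. Let $t\in(0,1]$ satisfy
  \begin{equation}\label{eq:cond}
    p_x\,2^{t\,b(|x|)}\le\frac1{2cq}
  \end{equation}
  for every $x$ which $G$ may call. Then
  \[
    \E_X\Bigl[\,|\cY_G(g,X)|^{\,t^c}\Bigr]\le 2^{s+1}.
  \]
\end{theorem}

By Markov's inequality, $\log|\cY_G(g,X)|$ exceeds
$t^{-c}(s+1+\log(1/\eps))$ with probability at most $\eps$. In the
notation of~\cite{HR11}, any random variable $Y\in\cY_G(g,X)$ therefore
has smooth max-entropy
\[
  \Hmax^\eps(Y|X)\le t^{-c}\bigl(s+1+\log(1/\eps)\bigr).
\]

Our distinguisher tests membership in $\cY_G(g,X)$.
Section~\ref{sec:entropy} proves Theorem~\ref{thm:moment}, which shows
that the test rejects most strings. Section~\ref{sec:test} shows that the
test does not help in breaking $g$, and Section~\ref{sec:lower} combines
the two. Matching constructions are given in Section~\ref{sec:tight}.

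\subsection{Related work and proof technique}

Earlier lower bounds for pseudorandom functions restrict the
construction, the reduction, or the output length. Miles and
Viola~\cite{MV11} exclude a single call when the output is one bit of the
answer. Beimel, Malkin, and Mazor~\cite{BMM24} prove that
Proposition~\ref{prop:ggm} is optimal among \emph{tree constructions}.
The closest work is that of Alon, Dinur, and
Venkitasubramaniam~\cite{ADV26}. They exclude
$o(\min\{n/\log n,\,d/\log d\})$ \emph{non-adaptive} calls, provided that
the number of times the reduction runs the adversary does not grow with
the adversary's number of queries. They ask whether this proviso can be
removed. For general reductions they give a bound in terms of the output
length, which is void for one-bit outputs.

For generators built from one-way permutations, Gennaro et
al.~\cite{GGKT05} bound the total number of calls, but not the number of
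rounds. Non-adaptive constructions of linear stretch were excluded for
restricted classes, such as those with constant-depth
post-processing~\cite{Vio05}; see also~\cite{BJP11,MV11}. Some restriction
on the security proof is unavoidable. Without one, non-uniform
non-adaptive constructions of polynomial stretch exist~\cite{MV11}.

We cast Theorem~\ref{thm:moment} as a moment bound, following Holenstein
and Renner~\cite{HR11}. They bound smooth entropies by estimating the
moment generating function of the information content directly. Concavity
lets the alphabet size alone control the rare large values, and
independence and Markov's inequality finish the argument. We face a
similar situation, since a call contributes $b$ bits with a tiny
probability $p$ and nothing otherwise. Two simpler estimates fail here.
The first moment of $|\cY_G|$ costs a factor $1+p2^b$ per call, which is
large. Hoeffding's inequality with a union bound over seeds lets the
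entropy grow from $s$ to about $b\sqrt{qs}$ in one round, and gives
nothing after $O(\log\log q)$ rounds. The moment of order $t$, in
contrast, costs only $1+p2^{tb}$ per call. We iterate this estimate,
lowering the order by a factor $t$ in each round.

Adding an oracle which breaks the construction goes back to
Simon~\cite{Sim98}, and Definition~\ref{def:bb} follows the two-oracle
approach of Hsiao and Reyzin~\cite{HR04}. Such oracles are analyzed
in~\cite{HH09,HS12} by changing the primitive at a random point, as we
also do. The adversary of~\cite{ADV26} already disregards the true answers
to certain frequent calls. The new ingredient is to disregard a
\emph{random} set of entries, chosen independently of the construction.
Its analysis uses a double counting in the style of Clarkson and
Shor~\cite{CS89}, and our handling of non-uniformity is in the spirit of
presampling~\cite{Unr07}.

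\section{Smooth max-entropy under erasures}\label{sec:entropy}

We first estimate the contribution of one round. Throughout we use that
$(\sum_i u_i)^t\le\sum_i u_i^t$ for $u_i\ge0$ and $t\in(0,1]$.

\begin{lemma}\label{lem:round}
  Let $Q$ be a set of at most $q$ strings satisfying~\eqref{eq:cond}, and
  let $\xi_x$, $x\in Q$, be independent bits with means $p_x$. Then
  \[
    \E\Bigl[\Bigl(\prod_{x\in Q}\bigl(1+2^{b(|x|)}\xi_x\bigr)\Bigr)^t\Bigr]
    \le e^{1/(2c)} .
  \]
\end{lemma}

\begin{proof}
  The left side is at most
  $\prod_{x\in Q}(1+p_x2^{t\,b(|x|)})\le(1+\frac1{2cq})^q$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:moment})]
  By storing answers, we may assume that $G$ never repeats a call. We
  describe its possible executions by a finite forest of depth $c$ whose
  roots are the $2^s$ seeds. A node $u$ of depth $j<c$ determines a seed
  and the answers in the first $j$ rounds, and hence the set $Q(u)$ of
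  calls in the next round. It has one child for each subset
  $K\subseteq Q(u)$ and each assignment of answers to the points of $K$.
  The calls in $Q(u)\setminus K$ are answered by $g$. The edge to this
  child has weight $\prod_{x\in K}\xi_{x,u}$, where for now $\xi_{x,u}$ is
  the indicator of $x\in X$.

  A node is \emph{alive} if all edges between it and its root have weight
  one. Let $Z_j$ be the number of living nodes of depth $j$. If $h$
  agrees with $g$ outside $X$, then the execution of $G^h(z)$ leads to a
  living leaf: at each node, take $K=Q(u)\cap X$ and the answers of $h$.
  A leaf determines the output, so
  \[
    |\cY_G(g,X)|\le Z_c\ .
  \]

  We claim that $\E[Z_c^{t^c}]$ does not decrease if the $\xi_{x,u}$ are
  replaced by bits which are independent over all pairs $(x,u)$ and have
  the same means. Make the replacement for one $x$ at a time. The number
  $Z_c$ is the sum, over leaves, of the product of the weights on the
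  path, and no path calls $x$ twice. Hence
  \[
    Z_c=w_0+\sum_u w_u\,\xi_{x,u}\ ,
  \]
  where the coefficients are nonnegative and depend only on the variables
  of points other than $x$. After conditioning on those, the claim is
  Lemma~\ref{lem:concave} for the concave function $y\mapsto y^{t^c}$.

  So assume that the $\xi_{x,u}$ are independent. A living node $u$ has
  exactly
  \[
    N_u=\prod_{x\in Q(u)}\bigl(1+2^{b(|x|)}\xi_{x,u}\bigr)
  \]
  living children. Write $\E_j$ for the expectation conditioned on the
  variables at nodes of depth less than $j$. These determine which nodes
  of depth $j$ are alive. Summing over these nodes and using
  Lemma~\ref{lem:round},
  \[
    \E_j\bigl[Z_{j+1}^{\,t}\bigr]\le\sum_u\E\bigl[N_u^t\bigr]
    \le e^{1/(2c)}Z_j\ .
  \]
  Since $t^j\le1$, Jensen's inequality gives
  \[
    \E_j\bigl[Z_{j+1}^{\,t^{j+1}}\bigr]
    \le\bigl(\E_j\bigl[Z_{j+1}^{\,t}\bigr]\bigr)^{t^j}
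    \le e^{1/(2c)}Z_j^{\,t^j}\ .
  \]
  As $Z_0=2^s$, we conclude that $\E[Z_c^{t^c}]\le e^{1/2}2^s\le2^{s+1}$.
\end{proof}

\begin{corollary}\label{cor:density}
  If, in addition, $G$ has output length $m$ with $t^cm\ge s+4$, then
  $\E_X[2^{-m}|\cY_G(g,X)|]\le1/8$.
\end{corollary}

\begin{proof}
  The density $2^{-m}|\cY_G(g,X)|$ lies in $[0,1]$, so it is at most its
  power $t^c$. That power has expectation at most $2^{s+1-t^cm}$.
\end{proof}

\section{A test which leaves the oracle secure}\label{sec:test}

\subsection{The two oracles}

Call an integer function $S(\ell)=\ell^{\omega(1)}$ \emph{admissible} if
there is an $\ell_0$ such that $8\le S(\ell)\le2^{\ell/26}$ for all
$\ell\ge\ell_0$. Fix such a function and put $L(\ell):=S(\ell)^5$.

A \emph{block} of length $\ell\ge\ell_0$ is a random subset of
$\bits^\ell$ which contains each point independently with probability
$4L(\ell)2^{-\ell}$. Let $X$ be the union of $L(\ell)$ blocks of each
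length $\ell\ge\ell_0$, all independent. Then $X$ contains each string
independently, and an $\ell$-bit string with probability
\begin{equation}\label{eq:p}
  p_\ell\le4\,S(\ell)^{10}\,2^{-\ell}\ .
\end{equation}
Independently of $X$, and independently at each length, let $g$ be a
uniform function in the generator case and a uniform permutation in the
permutation case.

The second oracle $D_g$ answers \emph{questions} $(G,y)$, where $G$ is
the description of a circuit with $g$-gates (and no $D$-gates):
\[
  D_g(G,y):=\begin{cases}1&\text{if }y\in\cY_G(g,X),\\
                         0&\text{otherwise.}\end{cases}
\]
Malformed questions receive the answer $0$. The same formula defines
$D_h$ for any oracle $h$ with the right lengths. Let $\Adv_\ell(g,X)$ be
the largest advantage against $g$ at length $\ell$ of a circuit with $g$-
and $D_g$-gates and size less than $S(\ell)$.

\begin{theorem}\label{thm:secure}
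  For $\ell\ge\ell_0$ we have $\E[\Adv_\ell(g,X)]\le27/S(\ell)^2$.
  Consequently, with probability one, $\Adv_\ell(g,X)\le1/S(\ell)$ for
  all large $\ell$.
\end{theorem}

For the rest of this section fix $\ell\ge\ell_0$, and fix $g$ and $X$
arbitrarily at all other lengths. Write $S=S(\ell)$, $L=S^5$, and
$\eta:=5S^{-3}$. Note that $2^{-\ell}\le S^{-26}$.

\subsection{Sensitive sets}

A \emph{query} is a call to $g$ or a question to $D_g$, of length less
than $S$. There are fewer than $2^S$ such questions, and the circuit in
each has fewer than $S$ gates. A set $R\subseteq\bits^\ell$ is
\emph{sensitive} for a query at $g$ if the answer can be changed by
changing $g$ inside $R$. Supersets of sensitive sets are sensitive. Let
$\sigma(g,X)$ be the maximum, over all queries, of the probability that a
set of $2L$ independent uniform points of $\bits^\ell$ is sensitive at $g$.

\begin{lemma}\label{lem:sens}
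  For every $g$ we have $\E_X[\sigma(g,X)]\le\eta$.
\end{lemma}

\begin{proof}
  Let $R$ be the set of the $2L$ points. For a call to $g$, it is
  sensitive only if it contains the point called. For an accepted
  question $(G,y)$, fix a computation $G^h(z)=y$ with $h=g$ outside $X$.
  If $R$ avoids the calls of this computation, the question stays accepted
  under all changes inside $R$. For these two kinds of query, $R$ is thus
  sensitive with probability at most $2LS2^{-\ell}\le S^{-3}$.

  It remains to treat rejected questions. For $w=(G,y)$ put $\alpha_w:=0$
  if $w$ is accepted, and otherwise
  \[
    \alpha_w:=\Pr_B\bigl[y\in\cY_G(g,X\cup B)\bigr],
  \]
  where $B$ is a fresh block of length $\ell$. If $R$ is sensitive for a
  rejected $w$, then $y\in\cY_G(g,X\cup R)$. By Chebyshev's inequality,
  $|B|\ge2L$ with probability at least $1-1/L\ge1/2$. Conditioned on any
  such size, $B$ is a uniform set of that size and can be coupled to
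  contain $R$. So $R$ is sensitive with probability at most $2\alpha_w$,
  and
  \begin{equation}\label{eq:sigma}
    \sigma(g,X)\le S^{-3}+2\max_w\alpha_w\ .
  \end{equation}

  We bound the $S$-th moment of $\alpha_w$ for fixed $w$. Take $L+S$
  independent blocks $B_1,\dots,B_{L+S}$ of length $\ell$, and let $X'$ be
  the fixed part of $X$ at the other lengths. Let $\cU$ be the family of
  index sets $I$ with
  \[
    y\in\cY_G\Bigl(g,\;X'\cup\bigcup_{i\in I}B_i\Bigr).
  \]
  It is closed under supersets. Its minimal members have at most $S$
  elements, because a computation of $G$ makes at most $S$ calls and each
  call needs at most one block.

  Call an index set $K$ \emph{critical} if its complement is not in $\cU$,
  but lies in $\cU$ once any single element of $K$ is added. A given $K$
  with $|K|=S$ is critical with probability exactly $\E_X[\alpha_w^S]$.
  Indeed, the $L$ blocks outside $K$ play the role of $X$, and the $S$
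  blocks in $K$ are independent copies of $B$. By
  Lemma~\ref{lem:critical} there are never more than $S^S$ critical sets
  of size $S$. Therefore
  \[
    \E_X[\alpha_w^S]\le S^S\Big/\binom{L+S}{S}
    \le\Bigl(\frac{S^2}{L}\Bigr)^S=S^{-3S}\ .
  \]
  Summing over the questions and using Jensen's inequality,
  \[
    \E_X\bigl[\max_w\alpha_w\bigr]
    \le\Bigl(\sum_w\E_X[\alpha_w^S]\Bigr)^{1/S}\le2S^{-3}\ .
  \]
  With~\eqref{eq:sigma} this proves the lemma.
\end{proof}

\subsection{Security against non-uniform circuits}

The best circuit depends on all of $g$, so it need not be independent of
any one change made to $g$. We therefore make $L$ random changes, and
place the challenge at one about which the circuit has little information.

\begin{proof}[Proof (of Theorem~\ref{thm:secure})]
  Let $A=A(g,X)$ be the first circuit attaining $\Adv_\ell(g,X)$. In the
  generator case, negate its output if necessary so that it accepts $g(x)$
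  at least as often as a uniform string. Then $A$ takes at most $2^{S+1}$
  values and makes at most $S$ queries. Write $A^h(v)$ for the run of
  this same circuit on input $v$ with the oracles $h$ and $D_h$. We will
  use the following observation, which follows by induction over the
  gates: if $h'$ differs from $h$ only inside $R$, and $R$ is not sensitive
  at $h$ for any query of $A^h(v)$, then $A^{h}(v)$ and $A^{h'}(v)$
  coincide.

  Choose pairs $e_i=(x_i,u_i)\in\bits^\ell\times\bits^{b(\ell)}$, for
  $i=1,\dots,L$, uniformly and independently of each other and of $(g,X)$.
  Obtain $\tg$ from $g$ by performing $L$ edits in turn. In the generator
  case, edit $i$ adds $u_i$ bitwise to the entry at $x_i$. In the
  permutation case, it swaps the entries at $x_i$ and $u_i$. For fixed
  $e=(e_1,\dots,e_L)$ the map $g\mapsto\tg$ is a bijection. Hence
  $(\tg,X)$ is distributed like $(g,X)$ and is independent of $e$.

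  Let $V:=(A,\tg,X)$. As the $e_i$ are independent, their mutual
  informations with $V$ satisfy
  \[
    \sum_{i=1}^L I(e_i;V)\le I(e;V)=I(e;A\mid\tg,X)\le S+1\ .
  \]
  Fix an index $j$ with $I(e_j;V)\le(S+1)/L$. By Pinsker's inequality, the
  statistical distance of $(V,e_j)$ from the product of its marginals is
  at most
  \[
    \sqrt{\frac{(S+1)\ln2}{2L}}\le S^{-2}=:\delta\ .
  \]
  Put $x:=x_j$. Put $v:=\tg(x_j)\oplus u_j$ in the generator case and
  $v:=\tg(u_j)$ in the permutation case. For fixed $\tg$ the map
  $e_j\mapsto(x,v)$ is a bijection. Thus:
  \begin{itemize}
  \item[$(*)$] up to statistical distance $\delta$, the variables
    $V,x,v$ are independent, with $x$ and $v$ uniform.
  \end{itemize}

  Let $h$ be $\tg$ with its entry at $x$ reset to $g(x)$. (It need not be
  a permutation.) Since $x$ is uniform and independent of $(g,X)$, the run
  $A^g(g(x))$ is the real experiment. We change it in three steps.

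  \emph{From $A^g(g(x))$ to $A^h(g(x))$.} The oracles $g$ and $h$ can
  differ only at the points $x_i$ with $i\ne j$ and, in the permutation
  case, at $u_1,\dots,u_L$. These are at most $2L$ independent uniform
  points. They are independent of $(g,X,x)$, which determines the first
  run. By Lemma~\ref{lem:sens} and a union bound over its queries, the
  runs differ with probability at most $S\eta$.

  \emph{From $A^h(g(x))$ to $A^h(v)$.} We have $v=g(x)$ unless edit $j$
  shares a position with another edit. This has probability at most
  $4L2^{-\ell}\le\eta$.

  \emph{From $A^h(v)$ to $A^{\tg}(v)$.} These runs differ only if $\{x\}$
  is sensitive at $\tg$ for a query of $A^{\tg}(v)$. This event is
  determined by $(V,x,v)$. If $x$ were uniform and independent of $(V,v)$,
  Lemma~\ref{lem:sens} would bound its probability by $S\eta$. By $(*)$,
  its probability is at most $S\eta+\delta$.

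  In the permutation case, $(*)$ also shows that $A^{\tg}(v)$ outputs $x$
  with probability at most $2^{-\ell}+\delta\le\eta+\delta$.

  In the generator case, let $v'$ be a fresh uniform string. By $(*)$, the
  acceptance probabilities of $A^{\tg}(v)$ and $A^{\tg}(v')$ differ by at
  most $\delta$. The points $x_1,\dots,x_L$ are independent of $(g,X,v')$,
  so $A^{\tg}(v')$ and $A^g(v')$ differ with probability at most $S\eta$.
  The last run is the ideal experiment.

  In both cases we obtain
  \[
    \E[\Adv_\ell(g,X)]\le3S\eta+2\eta+2\delta\le5S\eta+2\delta=27S^{-2}\ .
  \]
  This holds for every choice at the other lengths, and hence also on
  average. By Markov's inequality, $\Adv_\ell(g,X)>1/S(\ell)$ has
  probability at most $27/S(\ell)$. These probabilities have a finite sum,
  and the Borel--Cantelli lemma gives the second assertion.
\end{proof}

\section{Lower bounds on the number of rounds}\label{sec:lower}

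Both theorems use the same attack. For a function construction $F$, a
polynomially bounded $m$, and a list $\ba=(a_1,\dots,a_m)$ of inputs, let
\[
  G_\ba^g(z):=\bigl(F^g(z,a_1),\dots,F^g(z,a_m)\bigr).
\]
The evaluations run side by side, so $G_\ba$ has the same number $c$ of
rounds as $F$. For a generator construction, let $\ba$ be empty and
$G_\ba:=G$. In either case let $q$ be a polynomial bound on the number of
calls of $G_\ba$. We may assume $q,c\ge1$.

Given $\ba$ and a string $y\in\bits^m$, the distinguisher writes down a
circuit for $G_\ba$ and outputs $D_g(G_\ba,y)$. It has polynomial size and
accepts every genuine output.

\begin{lemma}\label{lem:attack}
  Let $S$ be admissible. Suppose that, for infinitely many $n$, there is a
  $t\in(0,1]$ such that $t^cm\ge s+4$ and every $G_\ba$
  satisfies~\eqref{eq:cond} for the set $X$ of Section~\ref{sec:test}.
  Then the construction is not black-box secure. The same holds if the
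  hypothesis is met after modifying $G_\ba$ to answer some calls from a
  built-in table of polynomially many entries of $g$.
\end{lemma}

\begin{proof}
  Fix such an $n$. As $X$ is independent of $g$ and $\ba$,
  Corollary~\ref{cor:density} applies for each fixed $g$ and $\ba$, with or
  without a built-in table. By Markov's inequality, with probability at
  least $3/4$ over $(g,X)$, the distinguisher accepts at most half of all
  pairs $(\ba,y)$. By Fatou's lemma, with probability at least $3/4$ this
  happens for infinitely many $n$.

  The labels given by a random function are uniform unless two of the
  $a_i$ are equal, which has probability at most $m^22^{-d}=o(1)$ when
  $d=\omega(\log n)$. So, for either kind of construction, with probability
  at least $3/4$ the distinguisher has advantage at least $1/4$ for
  infinitely many $n$. By Theorem~\ref{thm:secure}, with probability one,
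  all polynomial-size circuits with $g$- and $D_g$-gates have negligible
  advantage against $g$. Some pair $(g,D_g)$ has both properties.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:prf})]
  Suppose that $c\le C\log n$ for a constant $C$ and infinitely many $n$.
  For these $n$ take
  \[
    t:=\tfrac14\ ,\qquad m:=(s+4)\,4^c\ .
  \]
  Then $m$ is polynomially bounded and $t^cm=s+4$. Choose
  $S(\ell):=\lfloor2^{\ell/26}\rfloor$. By~\eqref{eq:p},
  \[
    p_\ell\,2^{t\,b(\ell)}\le4\cdot2^{10\ell/26-\ell+\ell/2}
    \le4\cdot2^{-\ell/9}\ ,
  \]
  so~\eqref{eq:cond} holds for all calls of length $\ell\ge9\log(8cq)$.
  There are at most $2(8cq)^9$ shorter strings, and we build their values
  into $G_\ba$. By Lemma~\ref{lem:attack}, the construction is not
  black-box secure.
\end{proof}

This attack has size polynomial in $n2^c$, while $g$ withstands circuits
of exponential size. For $d=n$, the same proof therefore shows that
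security $2^{\Omega(n)}$ requires $\Omega(n)$ rounds, which is the depth
of the original construction in~\cite{GGM86}.

\begin{proof}[Proof (of Theorem~\ref{thm:tradeoff})]
  If (b) fails for some $k$, set $m:=\lceil(s+4)n^k\rceil$. Then failure
  of either part means that, for every constant $C$,
  \begin{equation}\label{eq:fail}
    m\ge(s+4)\,\beta_C^{\,c}
  \end{equation}
  for infinitely many $n$. Choose $n_1<n_2<\cdots$ such
  that~\eqref{eq:fail} holds at $n_i$ with $C=13i$, and such that
  $26i\log\ell\le\ell$ for all $\ell\ge n_i$. Setting $S(\ell):=\ell^i$ for
  $n_i\le\ell<n_{i+1}$ gives an admissible function.

  For $n=n_i$, write $S=S(n)$ and let
  \[
    t:=\frac{n-13\log S}{b(n)}=\frac1{\beta_{13i}}\in(0,1]\ .
  \]
  Then $t^cm\ge s+4$ by~\eqref{eq:fail}. For large $i$ we have
  $S\ge\max\{q,c,8\}$, and~\eqref{eq:p} gives
  \[
    p_n\,2^{t\,b(n)}\le4S^{-3}\le\frac1{2cq}\ .
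  \]
  Lemma~\ref{lem:attack} now contradicts black-box security.
\end{proof}

\section{On the Optimality of the Bounds}\label{sec:tight}

Theorem~\ref{thm:prf} matches Proposition~\ref{prop:ggm} exactly. To judge
Theorem~\ref{thm:tradeoff}, we record what the standard constructions
achieve.

\begin{proposition}\label{prop:upper}
  Let $k=\lceil C\log n\rceil$ for a constant $C>0$, and let
  $\gamma:=(b(n)+k)/n$. Let $s\ge2(k+1)n$ and $c$ be efficiently
  computable, with $s\gamma^c$ polynomially bounded. In both cases there is
  a fully black-box generator with $c$ rounds and $m\ge\frac s2\gamma^c$.
\end{proposition}

\begin{proof}
  A secure $g$ is one-way in the generator case too. Indeed, an inverter
  succeeds on a uniform string at most half as often as on $g(x)$, and so
  yields a distinguisher. The Goldreich--Levin theorem~\cite{GL89} states
  that, for one-way $g$ and a uniform binary $k\times n$ matrix $M$ with
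  $k=O(\log n)$, the string $Mx$ is pseudorandom given $M$ and $g(x)$. Its
  reduction is black-box. Hence $(g(x),Mx)$ is pseudorandom given $M$.

  Use $kn$ seed bits for $M$ and the rest as a working string. In each
  round, apply $x\mapsto(g(x),Mx)$ to every complete $n$-bit piece of the
  working string, and keep the leftover bits. By a hybrid argument the
  final string is pseudorandom. A round changes the length from $u$ to
  some $u'$ with $u'-n\ge\gamma(u-n)$, and initially $u-n\ge s/2$.
\end{proof}

The best growth factor per round is therefore
$\frac{b(n)}n\bigl(1+O(\frac{\log n}n)\bigr)$. For $b(n)=O(n)$ the
correction term has the right order as well.

Part (b) can be compared with the tree of~\cite{GGM86} in the same way.
For $b(n)\ge2n$ one uses a tree of degree $\lfloor b(n)/n\rfloor$. For
$b(n)<2n$ one obtains each doubling from $\lceil n/(b(n)+k-n)\rceil$
successive calls. In both cases Levin's hashing reduces the number of
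leaves to any $n^{\omega(1)}$. This matches the bound
$\omega(\log n/\log(b(n)/n))$ whenever $b(n)-n=\omega(\log n)$. For
one-way permutations and logarithmic stretch, any $\omega(n)$ rounds
suffice, against the lower bound $\Omega(n)$.

\appendix

\section{Two elementary lemmas}

The first lemma is used in Section~\ref{sec:entropy}, and the second in
Section~\ref{sec:test}. Both are standard.

\begin{lemma}\label{lem:concave}
  Let $\varphi$ be concave on $[0,\infty)$, let $w_0,\dots,w_r\ge0$, and
  let $\xi,\xi_1,\dots,\xi_r$ be random bits with the same mean. Then
  \[
    \E\,\varphi\Bigl(w_0+\sum_{i=1}^r w_i\xi\Bigr)\le
    \E\,\varphi\Bigl(w_0+\sum_{i=1}^r w_i\xi_i\Bigr).
  \]
\end{lemma}

\begin{proof}
  We may assume that $W:=\sum_{i=1}^r w_i>0$. By concavity,
  \[
    \varphi\Bigl(w_0+\sum_{i=1}^r w_i\xi_i\Bigr)
    \ge\sum_{i=1}^r\frac{w_i}W\,\varphi(w_0+W\xi_i)\ .
  \]
  The right side has expectation $\E\,\varphi(w_0+W\xi)$.
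\end{proof}

\begin{lemma}\label{lem:critical}
  Let $\cU$ be a family of subsets of a finite set $N$ which is closed
  under supersets and whose minimal members have at most $q$ elements. Call
  $K\subseteq N$ critical if $N\setminus K\notin\cU$ but
  $(N\setminus K)\cup\{i\}\in\cU$ for all $i\in K$. Then at most $q^k$ sets
  of size $k$ are critical.
\end{lemma}

\begin{proof}
  For each $J$ with $N\setminus J\in\cU$, fix a minimal member
  $W(J)\subseteq N\setminus J$ of $\cU$. Let $K$ be critical and
  $J\subsetneq K$. Then $N\setminus J\in\cU$, so $W(J)$ is defined. Since
  $N\setminus K\notin\cU$, the set $W(J)$ contains an element of
  $K\setminus J$. Thus $K$ can be built from $J=\emptyset$ in $k$ steps,
  each of which adds one of the at most $q$ elements of $W(J)$.
\end{proof}

\end{document}
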